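\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\renewcommand{\d}{\,{\rm d}}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}
\newcommand{\dist}{\mathop{\mathrm{dist}}}
\newcommand{\Tr}{\mathop{\mathrm{Tr}}}
\newcommand{\LL}{{\cal L}}
\newcommand{\OO}{{\cal O}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\proof}{{\noindent \bf Proof:\ }}
\def\QED{\mbox{}\hfill$\Box$}

\begin{document}

\title{Spectral bounds for large skew-symmetric perturbations of the
Laplacian, and the Batchelor scale of steady flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the advection-diffusion operator $P_\nu = -\nu\Delta +
u\cdot\nabla$ on a closed manifold of dimension $d$, where $u$ is a
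smooth, steady, divergence-free vector field and $\nu > 0$ is small. Let
$\Sigma(\nu)$ be the smallest real part of a nonzero eigenvalue of
$P_\nu$. For steady flows, the Batchelor scale conjecture asserts that
$\Sigma(\nu)$ remains bounded as $\nu \to 0$. We prove this for every
flow that has a closed orbit, and we show that $\limsup\Sigma(\nu)$ is at
most $d$ times the instability exponent of any such orbit. For an
arbitrary flow, we bound $\Sigma(\nu)$ by a multiple of the maximal
strain rate, for all small $\nu$ outside a doubly exponentially sparse
set. The proofs combine quadratic approximations, a non-unitary
deformation, and the positivity of the trace of the semigroup.
\end{abstract}

\section{Introduction}\label{intro}

A large conservative term can greatly accelerate the relaxation of a
dissipative system, and many techniques are available to bound the
resulting decay rate from below. It is much harder to show that the
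acceleration has a limit. This requires the existence of eigenvalues in a
prescribed region, for an operator which is very far from being normal.

We address this question for the equation of a passive scalar,
\begin{equation}\label{AD}
  \partial_t\theta + u\cdot\nabla\theta \,=\, \nu\Delta\theta~, \qquad
  \theta(0) = \theta_0~,
\end{equation}
on a smooth, compact, connected Riemannian manifold $M$ without boundary,
of dimension $d \ge 2$. The vector field $u$ is smooth, divergence-free
and independent of time. We denote its flow by $\phi_t$, and its maximal
strain rate by
\[
  L_u \,=\, \max\bigl\{|\langle\nabla_v u,v\rangle|\,;\, v \in TM\,,~
  |v| = 1\bigr\}~,
\]
so that $\|D\phi_t\| \le e^{L_u|t|}$. The operator $P_\nu = -\nu\Delta +
u\cdot\nabla$, acting on $L^2(M)$ with domain $H^2(M)$, has compact
resolvent. It vanishes on constants, and it is strictly accretive on the
invariant subspace of functions with zero mean. Our main object is the
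{\em spectral bound}
\begin{equation}\label{Sigmadef}
  \Sigma(\nu) \,=\, \inf\bigl\{\Re\lambda\,;\, \lambda \in
  \sigma(P_\nu)\setminus\{0\}\bigr\}~.
\end{equation}
We also denote by $N_\nu(R)$ the number of nonzero eigenvalues with
$\Re\lambda \le R$. Eigenvalues are always counted with their algebraic
multiplicity.

Batchelor \cite{Ba} predicted that diffusion stops the filamentation of
the scalar at the length scale $(\nu/L_u)^{1/2}$. If the width of the
filaments is measured by $\ell(t) = \|\theta(t)\|/\|\nabla\theta(t)\|$,
where $\|\cdot\|$ is the $L^2$ norm, this becomes a spectral statement.

\begin{lemma}\label{elem}
Assume that $\Sigma(\nu) < \infty$. For all real data $\theta_0 \in
L^2(M)$ with zero mean, except those in a proper closed subspace, there
exists $c > 0$ such that $\|\theta(t)\| \ge c\,e^{-\Sigma(\nu)t}$ for all
$t \ge 0$, and
\[
  \lim_{t\to\infty}\frac1t\int_0^t \frac{\d s}{\ell(s)^2} \,=\,
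  \frac{\Sigma(\nu)}{\nu}~.
\]
\end{lemma}

The proof is given in Appendix~\ref{appendix}. The {\em Batchelor scale
conjecture} is the assertion that the exponential decay rate of the scalar
stays bounded as $\nu \to 0$, see \cite{MD,HPRY}. For steady flows it
reads
\begin{equation}\label{conj}
  \limsup_{\nu\to0}\,\Sigma(\nu) \,<\, \infty~.
\end{equation}

Let us recall what is known. For general time-dependent flows, the
available lower bounds on $\|\theta(t)\|$ are doubly exponential
\cite{Po,MD}, and superexponential decay can occur \cite{Ro}. For flows
generated by the stochastic Navier-Stokes equations, the decay rate is at
most a negative power of $\nu$ \cite{HPRY}. A uniform bound is obtained in
\cite{CC} for a particular flow which is white in time, and shear flows
are treated in \cite{HX}. In the steady case, \eqref{conj} is known for
two special classes. If the flow has a nonconstant eigenfunction in
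$H^1(M)$, then $\Sigma(\nu) = \OO(\nu)$; otherwise $\Sigma(\nu)/\nu \to
\infty$ \cite{FHPS,CKRZ}. If the flow is Anosov, the eigenvalues converge
to the Pollicott-Ruelle resonances \cite{DZ}, of which there are
infinitely many \cite{JZ}. We are not aware of a general bound, uniform in
$\nu$, beyond such integrable or uniformly hyperbolic situations.

A related question arises in the work of Gallagher, Gallay and Nier \cite{GGN}
on large skew-symmetric perturbations of the harmonic oscillator. They
show that the spectral bound can be much larger than the pseudospectral
bound $\Psi$, the inverse of the supremum of the resolvent norm on the
imaginary axis. Hence quasimodes give no upper bound on $\Sigma$. To reach
the spectrum itself, they deform the operator by a non-unitary similarity,
which preserves the eigenvalues and improves the numerical range. They
then predict the lowest eigenvalues from a competition between local
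quadratic models. Two similar devices appear below, with closed orbits and
stagnation points in the role of the critical points of the potential.

In our setting the eigenvalues of a local model need not be close to those
of $P_\nu$. We therefore apply these devices to the trace
\[
  Z_\nu(t) \,=\, \Tr e^{-tP_\nu}~.
\]
The kernel of $e^{-tP_\nu}$ is positive, so that no local contribution to
$Z_\nu(t)$ can be cancelled by the rest of the flow. Moreover, unlike the
norm of the semigroup, the trace is controlled by the eigenvalues alone.

\begin{lemma}\label{trace}
\textbf{i)} Let $A$ be an operator with compact resolvent and eigenvalues
$\lambda_j$. Let $H$ be the self-adjoint operator associated with a closed
nonnegative form $h$, and assume that $\Re\langle Av,v\rangle \ge h(v)$
for all $v \in D(A) \subset D(h)$. Then $\sum_j e^{-t\Re\lambda_j} \le
\Tr e^{-tH}$ for all $t > 0$.\\[1mm]
\textbf{ii)} There exists $C > 0$, depending only on $M$, such that
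\begin{equation}\label{Zbound}
  |Z_\nu(t) - 1| \,\le\, N_\nu(R) + C\,\nu^{-d/2}\,e^{-R(t-1)}~,
\end{equation}
for all $\nu \in (0,1]$, $t \ge 1$ and $R > 0$.
\end{lemma}

This lemma is also proved in Appendix~\ref{appendix}. It reduces
\eqref{conj} to showing that $Z_\nu(t)$ is not close to $1$ at some time
$t$ of order $\log(1/\nu)$. Producing eigenvalues from the peaks of a
positive trace is a classical idea in the theory of resonances, see
\cite{SZ}, and \cite{JZ} with its appendices by Naud. The peaks of $Z_\nu$
at the periods of closed orbits appear in Gaspard's weak-noise trace
formula \cite{Ga}. What we need here are estimates on logarithmically long
times, without any assumption on the global dynamics.

If $\phi_T(x_0) = x_0$ for some $T > 0$, and if $\mu_1,\dots,\mu_d$ are
the eigenvalues of $D\phi_T(x_0)$, we define the {\em instability
exponent}
\begin{equation}\label{Lambdadef}
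  \Lambda(x_0) \,=\, \frac1T\sum_{k=1}^d \log\max(1,|\mu_k|)~.
\end{equation}
A zero of $u$ is {\em hyperbolic} if $\nabla u$ has no eigenvalue on the
imaginary axis at that point. Closed orbits are understood to be
nonstationary. Our first main result is:

\begin{theorem}\label{thm1}
Assume that $x_0$ lies on a closed orbit, and set $\alpha = 1/2$, or that
$x_0$ is a non-hyperbolic zero of $u$, and set $\alpha = 1/4$. Then
\begin{equation}\label{main1}
  \limsup_{\nu\to0}\,\Sigma(\nu) \,\le\, \frac{d\,\Lambda(x_0)}{2\alpha}
  \,\le\, \frac{d(d-1)}{4\alpha}\,L_u~.
\end{equation}
More precisely, for any $R > d\Lambda(x_0)/(2\alpha)$,
\begin{equation}\label{count}
  \liminf_{\nu\to0}\,\frac{\log N_\nu(R)}{\log(1/\nu)} \,\ge\,
  \alpha - \frac{d\,\Lambda(x_0)}{2R}~.
\end{equation}
\end{theorem}

Thus a single closed orbit implies \eqref{conj}. In dimension three the
bound is $3L_u$, and the theorem applies to all Reeb flows \cite{Ta} and
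to all nonvanishing fields with positive topological entropy \cite{Ka,LS}.
In any dimension, closed orbits exist for $C^1$-generic divergence-free
fields \cite{PR}. The theorem also shows that $\Sigma(\nu) \to 0$ as soon
as one closed orbit has all its multipliers on the unit circle, with no
twist or non-resonance condition.

The order of magnitude in \eqref{main1} is optimal, because
$\liminf\Sigma(\nu) > 0$ for geodesic flows in negative curvature
\cite{DZ}. For these flows we recover the phenomenon $\Sigma \gg \Psi$ of
\cite{GGN}. Indeed the pseudospectral bound of $P_\nu$ on functions with
zero mean is always $\OO(1/\log(1/\nu))$, by \cite{MD} and \cite{We}.

Our second main result makes no assumption on the flow.

\begin{theorem}\label{thm2}
There exist constants $C_d, K_d > 1$, depending only on $d$, with the
following property. For any $u$ and any $L > L_u$, there exist $\nu_0 > 0$
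and a sequence $(\nu_j)_{j\ge1}$ in $(0,\nu_0]$, possibly finite or empty,
such that $\nu_{j+1} \le \nu_j^2/L$ and
\begin{equation}\label{main2}
  \Sigma(\nu) \,\le\, C_d\,L~, \quad \hbox{for all }\,
  \nu \in (0,\nu_0] \setminus \bigcup_{j\ge1}\,[\nu_j/K_d\,,\,\nu_j]~.
\end{equation}
\end{theorem}

Among the $n$ first dyadic intervals of diffusivities, at most $\OO(\log
n)$ meet the exceptional set. In particular, no smooth steady flow
satisfies $\Sigma(\nu) \to \infty$ as $\nu \to 0$. We do not know whether
the exceptional set can always be removed, and this is the only part of
\eqref{conj} that we leave open. It concerns a narrow class of flows of
Liouville type, and the possible loss is small:

\begin{proposition}\label{prop3}
\textbf{i)} For any $u$, we have $\Sigma(\nu) = o(\log(1/\nu))$ as $\nu
\to 0$.\\[1mm]
\textbf{ii)} If \eqref{conj} fails, the flow has no closed orbit, but
there exist times $t_j \to \infty$ and points $x_j$ with $\inf_j|u(x_j)| >
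0$ such that
\[
  t_j^{-1}\log\dist(\phi_{t_j}(x_j),x_j) \,\longrightarrow\, -\infty~.
\]
\end{proposition}

We make no claim about time-dependent flows. Our argument uses the neutral
direction given by $u$ itself, and without such a direction the conclusion
can be false: a hyperbolic automorphism of the torus, alternated with
diffusion, produces superexponential decay \cite{FW}.

\medskip
In Section~\ref{kernel} we establish two-sided bounds on the kernel of
$e^{-tP_\nu}$ and justify its quadratic approximation along an orbit.
Theorem~\ref{thm1} is proved in Section~\ref{periodic}. In
Section~\ref{general} we bound the contribution of hyperbolic zeros by
deforming $P_\nu$ into a perturbed harmonic oscillator, and we prove
Theorem~\ref{thm2} and Proposition~\ref{prop3} by comparing two different
diffusivities. Appendix~\ref{appendix} contains the proofs of
Lemmas~\ref{elem} and \ref{trace}.


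\section{Kernel estimates}\label{kernel}

Given $L > L_u$, replacing $(u,\nu)$ by $(u/L,\nu/L)$ divides $P_\nu$ by
$L$. We therefore assume from now on that $L_u < L = 1$, so that
\begin{equation}\label{lip}
  \dist(\phi_t(x),\phi_t(y)) \,\le\, e^{L_u|t|}\dist(x,y) \,\le\,
  e^{|t|}\dist(x,y)~.
\end{equation}
Unless otherwise stated, the constants $c, C > 0$ may depend on $M$ and
$u$, but not on $\nu$.

Let $p_t(x,y)$ be the solution of \eqref{AD}, in the variables $(t,y)$,
with initial data $\delta_x$. We write $p_t^\nu$ when the diffusivity must
be specified. This kernel is smooth and positive for $t > 0$, it has unit
integral in each variable, and
\begin{equation}\label{Zdiag}
  Z_\nu(t) \,=\, \int_M p_t(x,x)\d x~.
\end{equation}
We first compare it with Gaussian barriers, in the manner of \cite{CY}.
Bounds of a similar form on $\R^d$ can be found in \cite{DM}. Set
\[
  \sigma_+(t) \,=\, e^{2t}-1~, \qquad \sigma_-(t) \,=\, 1-e^{-2t}~,
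\]
and fix $r_0 > 0$ smaller than half the injectivity radius of $M$.

\begin{lemma}\label{gauss}
If $\nu > 0$ is sufficiently small, then for all $t > 0$ and $x,y \in M$,
\begin{equation}\label{twosided}
  \frac{1}{(2\pi\nu\sigma_+)^{d/2}}\exp\Bigl(-\frac{r^2}{2\nu\sigma_-}
  \Bigr) \,\le\, p_t(x,y) \,\le\, \frac{1}{(2\pi\nu\sigma_-)^{d/2}}
  \exp\Bigl(-\frac{\min(r,r_0)^2}{2\nu\sigma_+}\Bigr)~,
\end{equation}
where $r = \dist(\phi_t(x),y)$ and $\sigma_\pm = \sigma_\pm(t)$.
\end{lemma}

\proof Fix $x$, and let $D = \partial_t + u\cdot\nabla$ and $\LL = D -
\nu\Delta$. For a function of the form $\rho =
a(t)\exp(-\psi/(2\nu\sigma(t)))$, we have
\begin{equation}\label{Lrho}
  \frac{\LL\rho}{\rho} \,=\, \frac{a'}{a} + \frac{\sigma'\psi}
  {2\nu\sigma^2} - \frac{D\psi}{2\nu\sigma} + \frac{\Delta\psi}{2\sigma}
  - \frac{|\nabla\psi|^2}{4\nu\sigma^2}~.
\end{equation}
The function $r$ is Lipschitz in $(t,y)$, and \eqref{lip} gives $|Dr| \le
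L_u r$ almost everywhere. We shall also use the identities $\sigma_\pm' =
2 \pm 2\sigma_\pm$ and $\sigma_\pm'/\sigma_\pm = 2/\sigma_\mp$.

For the lower bound we take $\psi = r^2$, $\sigma = \sigma_-$ and $a =
(2\pi\nu\sigma_+)^{-d/2}$, so that $a'/a = -d/\sigma$. Then
$|\nabla\psi|^2 = 4\psi$ almost everywhere, and the Laplacian comparison
theorem gives $\Delta\psi \le 2d + C\psi$ on $M$ in the sense of
distributions. Hence
\[
  \LL\rho \,\le\, \frac{\rho\,\psi}{2\nu\sigma^2}\Bigl(\sigma' - 2 +
  (2L_u + C\nu)\sigma\Bigr) \,\le\, 0~,
\]
provided $2L_u + C\nu \le 2$.

For the upper bound we take $\psi = \chi(r^2)$, where $\chi$ is smooth,
concave and nondecreasing, $\chi(s) = s$ for $s \le r_0^2$, and $\chi$ is
constant for $s \ge 4r_0^2$. Then $\psi$ is smooth and $\psi \ge
\min(r,r_0)^2$. Since $\chi' \le 1$ and $s\chi'(s) \le \chi(s)$, we have
$|\nabla\psi|^2 \le 4\psi$ and $|D\psi| \le 2L_u\psi$. Moreover
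$\Delta\psi \ge 2d - C\psi$, because $\Delta\psi = 2d + \OO(r^2)$ for $r
\le r_0$ and $\psi \ge r_0^2$ elsewhere. With $\sigma = \sigma_+$ and $a =
(2\pi\nu\sigma_-)^{-d/2}$, we obtain
\[
  \LL\rho \,\ge\, \frac{\rho\,\psi}{2\nu\sigma^2}\Bigl(\sigma' - 2 -
  (2L_u + C\nu)\sigma\Bigr) \,\ge\, 0~.
\]

In both cases $\rho(t) \to \delta_x$ as $t \to 0$, since $\sigma_\pm(t)
\sim 2t$. If $f \ge 0$ is smooth, the map $s \mapsto \langle\rho(s),
e^{-(t-s)P_\nu^*}f\rangle$ is therefore monotone on $(0,t]$, and it tends
to $\int p_t(x,y)f(y)\d y$ as $s \to 0$. This gives \eqref{twosided}. \QED

\medskip
We next identify the limit of the kernel at distance $\sqrt\nu$ from an
orbit. Given $x_0 \in M$, let $A(t,s) = D\phi_{t-s}(\phi_s(x_0))$ be the
linearized flow, and define on the tangent space at $\phi_t(x_0)$ the
positive matrix
\[
  Q(t) \,=\, 2\int_0^t A(t,s)A(t,s)^*\d s~.
\]
The quadratic model along this orbit has the Gaussian kernel
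\begin{equation}\label{mehler}
  k_t(a,b) \,=\, \frac{1}{\sqrt{\det(2\pi Q(t))}}\exp\Bigl(-\frac12
  \bigl|Q(t)^{-1/2}(b - A(t,0)a)\bigr|^2\Bigr)~.
\end{equation}

\begin{lemma}\label{quadratic}
Fix $t > 0$. Along a sequence $\nu \to 0$, let $z_\nu \to x_0$, and let
$a_\nu \to a$, $b_\nu \to b$ be tangent vectors at $z_\nu$ and
$\phi_t(z_\nu)$ respectively. Then
\[
  \nu^{d/2}\,p_t\Bigl(\exp_{z_\nu}(\sqrt\nu\,a_\nu)\,,\,
  \exp_{\phi_t(z_\nu)}(\sqrt\nu\,b_\nu)\Bigr) \,\longrightarrow\,
  k_t(a,b)~.
\]
\end{lemma}

\proof Choose orthonormal frames at $z_\nu$ which converge as $\nu \to 0$.
Parallel transport along the orbit identifies the tangent spaces at
$\phi_s(z_\nu)$ with $\R^d$. For $s > 0$ and $|\xi| < r_0/\sqrt\nu$, let
\[
  \Theta_\nu(s,\xi) \,=\, \nu^{d/2}\,p_s\Bigl(\exp_{z_\nu}(\sqrt\nu\,
  a_\nu)\,,\,\exp_{\phi_s(z_\nu)}(\sqrt\nu\,\xi)\Bigr)~.
\]
The chart moves with the flow at its center. Hence $\Theta_\nu$ solves a
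parabolic equation whose coefficients converge, in $C^\infty$ on compact
sets, to those of
\begin{equation}\label{OU}
  \partial_s\Theta + (B(s)\xi)\cdot\nabla\Theta \,=\, \Delta\Theta~,
  \qquad B(s) = \nabla u(\phi_s(x_0))~, \quad \Tr B(s) = 0~.
\end{equation}
By Lemma~\ref{gauss}, $\Theta_\nu$ is bounded on compact subsets of
$(0,\infty)\times\R^d$. By interior Schauder estimates, every subsequence
has a further subsequence which converges locally uniformly to a solution
$\Theta$ of \eqref{OU}. In the limit, \eqref{twosided} holds for $\Theta$
with $\nu = 1$, $r_0 = \infty$ and $r = |\xi - A(s,0)a|$. These bounds
show that $\Theta(s) \to \delta_a$ as $s \to 0$ and that $\Theta$ has
Gaussian decay. Taking the Fourier transform of \eqref{OU} and integrating
along characteristics, we find $\Theta(s,\xi) = k_s(a,\xi)$. \QED


\section{Trace estimates near a periodic point}\label{periodic}

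In this section we prove Theorem~\ref{thm1}. In both cases of the theorem,
there exist $T > 0$ and a unit vector $v$ such that
\begin{equation}\label{neutral}
  \phi_T(x_0) \,=\, x_0~, \qquad Av \,=\, v~, \quad \hbox{where}\quad
  A = D\phi_T(x_0)~.
\end{equation}
For a closed orbit, $v$ is parallel to $u(x_0)$. If $x_0$ is a zero and
$i\omega$ is an eigenvalue of $\nabla u(x_0)$, with $\omega \in \R$, it
suffices to take $T$ such that $\omega T \in 2\pi{\mathbb Z}$.

We write $\Lambda = \Lambda(x_0)$. One of the multipliers $\mu_k$ equals
$1$, their product has modulus $1$, and $|\log|\mu_k|| \le L_uT$. Thus
$2\Lambda \le (d-1)L_u$, which is the second inequality in \eqref{main1}.

\begin{lemma}\label{model}
There exists $c_0 > 0$ such that, for all integers $m \ge 1$ and all $a,b
\in T_{x_0}M$ with $|a|, |b| \le 1$,
\[
  k_{mT}(a,b) \,\ge\, c_0\,m^{-d^2}\,e^{-\Lambda mT}~.
\]
\end{lemma}

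\proof Let $Q_m = Q(mT)$. By periodicity, $Q_m = \sum_{j=0}^{m-1}
A^jQ_1(A^*)^j$. In particular $Q_m \ge Q_1$ and $Q_m \ge
A^{m-1}Q_1(A^*)^{m-1}$, so that
\[
  |Q_m^{-1/2}(b - A^ma)| \,\le\, |Q_1^{-1/2}b| + |Q_1^{-1/2}Aa| \,\le\,
  C~.
\]
To estimate the determinant, let $w_1,\dots,w_d$ be a complex basis of
generalized eigenvectors of $A^*$, associated with $\mu_1,\dots,\mu_d$.
Then
\[
  \langle Q_mw_k,w_k\rangle \,\le\, C\sum_{j=0}^{m-1}|(A^*)^jw_k|^2
  \,\le\, C\,m^{2d}\max(1,|\mu_k|)^{2m}~.
\]
Hadamard's inequality gives $\det Q_m \le C\prod_k\langle Q_mw_k,
w_k\rangle \le Cm^{2d^2}e^{2\Lambda mT}$, and the result follows from
\eqref{mehler}. \QED

\medskip
We shall use two elementary volume bounds, valid for small $\nu$. First,
any ball of radius $\sqrt\nu$ has volume at least $\kappa_d\,\nu^{d/2}$,
where $\kappa_d \in (0,1)$ depends only on $d$. Next, if $\Gamma \subset
M$ is connected with diameter $\ell \ge \sqrt\nu$, then
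\begin{equation}\label{tube}
  {\rm Vol}\,\bigl\{x \in M\,;\, \dist(x,\Gamma) < \sqrt\nu\bigr\}
  \,\ge\, c\,\ell\,\nu^{(d-1)/2}~,
\end{equation}
because this set contains at least $c\ell/\sqrt\nu$ disjoint balls of
radius $\sqrt\nu$.

\bigskip\noindent{\bf Proof of Theorem~\ref{thm1}:}
Fix $\delta \in (0,1/4)$. We choose $m$ so large that, with $\tau = mT$,
\begin{equation}\label{mchoice}
  \frac12\,\kappa_d\,c_0\,m^{-d^2} \,\ge\, e^{-\delta\tau}~.
\end{equation}
We then define an arc $\Gamma_\nu$ by
\[
  \Gamma_\nu = \{\phi_s(x_0)\,;\, 0 \le s \le \nu^\delta\}~, \quad
  \hbox{or}\quad \Gamma_\nu = \{\exp_{x_0}(sv)\,;\, 0 \le s \le
  \nu^{1/4+\delta}\}~,
\]
according as $x_0$ lies on a closed orbit or is a zero of $u$. This arc
shrinks to $x_0$, and its diameter is comparable to
$\nu^{1/2-\alpha+\delta}$. Moreover
\[
  \dist(\phi_\tau(z),z) \,=\, o(\sqrt\nu)~, \quad \hbox{uniformly for }
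  z \in \Gamma_\nu~.
\]
Indeed this distance vanishes in the first case, and it is $\OO(s^2)$ in
the second case by \eqref{neutral}.

We claim that, if $\nu$ is small enough,
\begin{equation}\label{onestep}
  p_\tau(x,y) \,\ge\, \frac12\,c_0\,m^{-d^2}e^{-\Lambda\tau}\nu^{-d/2}~,
  \quad \hbox{for all } z \in \Gamma_\nu \hbox{ and } x,y \in
  B(z,\sqrt\nu)~.
\end{equation}
If not, we can find a sequence of counterexamples to which
Lemma~\ref{quadratic} applies, with $|a|, |b| \le 1$. This contradicts
Lemma~\ref{model}.

We now write $p_{n\tau}$ as the composition of $n$ kernels $p_\tau$, and
we restrict all intermediate points to $B(z,\sqrt\nu)$. By positivity,
\eqref{mchoice} and \eqref{onestep} give
\[
  p_{n\tau}(x,x) \,\ge\, \nu^{-d/2}\,e^{-(\Lambda+\delta)n\tau}~, \quad
  \hbox{for all } n \ge 1~,
\]
whenever $\dist(x,\Gamma_\nu) < \sqrt\nu$. The smallness condition on
$\nu$ does not depend on $n$. Using \eqref{Zdiag} and \eqref{tube}, we
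arrive at
\begin{equation}\label{peak}
  Z_\nu(n\tau) \,\ge\, c\,\nu^{-\alpha+\delta}\,
  e^{-(\Lambda+\delta)n\tau}~, \quad \hbox{for all } n \ge 1~.
\end{equation}

Finally, let $R > d\Lambda/(2\alpha)$, and let $t$ be the first multiple
of $\tau$ which exceeds $\frac{d}{2R}\log(1/\nu)$. The last term in
\eqref{Zbound} is then bounded independently of $\nu$, so that
\[
  N_\nu(R) \,\ge\, c\,\nu^{-\beta} - C~, \quad \hbox{where}\quad
  \beta \,=\, \alpha - \delta - \frac{d(\Lambda+\delta)}{2R}~.
\]
The exponent $\beta$ is positive if $\delta$ is small, and letting $\delta
\to 0$ we obtain \eqref{count}. In particular $\Sigma(\nu) \le R$ for all
small $\nu$, which proves \eqref{main1}. \QED


\section{Spectral upper bounds for general flows}\label{general}

If $u$ has a non-hyperbolic zero, Theorem~\ref{thm1} gives $\Sigma(\nu)
\le d^2$ for all small $\nu$, and there is nothing more to prove. We thus
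assume in this section that all zeros of $u$ are hyperbolic. In particular
there are finitely many of them.

\subsection{The contribution of the zeros}

Given a smooth open set $\Omega \subset M$, we denote by $q_t(x,y)$ the
kernel of the semigroup generated by $-P_\nu$ in $\Omega$ with Dirichlet
conditions, extended by zero. Then $0 \le q_t \le p_t$, and the trace of
that semigroup is $Z_\nu^\Omega(t) = \int q_t(x,x)\d x$. If $u$ does not
vanish, the sets $\Omega$, $\Omega'$ below are empty.

\begin{lemma}\label{deform}
There exists a smooth neighborhood $\Omega$ of the zeros of $u$ such that
$Z_\nu^\Omega(t) \le Ce^{-ct}$ for all $t \ge 1$ and all $\nu \in (0,1]$.
\end{lemma}

\proof We take for $\Omega$ a union of small disjoint coordinate balls
centered at the zeros, and it is sufficient to consider one of them. In
local coordinates $u(y) = By + \OO(|y|^2)$, where $B$ has no eigenvalue on
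the imaginary axis. Hence there exists a real quadratic form $V$ such that
$By\cdot\nabla V(y) \ge 2|y|^2$. If the ball is small enough, we have
$u\cdot\nabla V \ge |y|^2$ and $|\nabla V|^2 \le C|y|^2$ in $\Omega$.

For $\gamma > 0$, the deformed operator
\[
  \widetilde P_\nu \,=\, e^{-\gamma V/\nu}\,P_\nu\,e^{\gamma V/\nu}~,
  \qquad D(\widetilde P_\nu) = H^2(\Omega)\cap H^1_0(\Omega)~,
\]
has the same eigenvalues as the Dirichlet realization of $P_\nu$. Since
$u$ is divergence-free, we find
\begin{align*}
  \Re\langle\widetilde P_\nu f,f\rangle \,&=\, \int_\Omega\Bigl(
  \nu|\nabla f|^2 + \frac{\gamma\,u\cdot\nabla V - \gamma^2|\nabla V|^2}
  {\nu}\,|f|^2\Bigr) \\
  \,&\ge\, \int_\Omega\Bigl(\nu|\nabla f|^2 + \frac{\gamma}{2\nu}\,
  |y|^2|f|^2\Bigr) \,=:\, h(f)~,
\end{align*}
if $\gamma$ is small enough, independently of $\nu$. By the min-max
principle, the eigenvalues of the form $h$ on $H^1_0(\Omega)$ are bounded
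from below by a fixed multiple of those of the Euclidean harmonic
oscillator $-\nu\Delta_y + |y|^2/\nu$. The latter are the numbers $2|m| +
d$ with $m \in \N^d$, which do not depend on $\nu$. Lidskii's theorem (see
Appendix~\ref{appendix}) and Lemma~\ref{trace}-\textbf{i)} now give
\[
  Z_\nu^\Omega(t) \,\le\, \sum_{m\in\N^d}e^{-ct(2|m|+d)} \,\le\,
  Ce^{-ct}~, \quad \hbox{for } t \ge 1~.
\]
\QED

\medskip
We fix a smaller open neighborhood $\Omega'$ of the zeros such that
$\phi_s(\Omega')$ stays at a positive distance from $M\setminus\Omega$ for
$0 \le s \le 1$. On the compact set $M' = M\setminus\Omega'$, the speed
$|u|$ is bounded away from zero.

\begin{lemma}\label{split}
If $\nu$ is sufficiently small, then for all integers $n \ge 2$,
\begin{equation}\label{Zsplit}
  Z_\nu(n) \,\le\, Ce^{-cn} + Cn\,e^{-c/\nu} + n\int_{M'}p_n(x,x)\d x~.
\end{equation}
\end{lemma}

\proof Let $x \in \Omega'$. Lemma~\ref{gauss} shows that $p_s(x,y) \le
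Ce^{-c/\nu}$ for $y \notin \Omega$ and $0 < s \le 1$. The function
$(p_s-q_s)(x,\cdot)$ solves \eqref{AD} in $\Omega$ with zero initial data,
so the maximum principle yields
\begin{equation}\label{exit}
  0 \,\le\, (p_1-q_1)(x,y) \,\le\, Ce^{-c/\nu}~, \quad \hbox{for all }
  x \in \Omega'\,,~ y \in M~.
\end{equation}
Denoting by $*$ the composition of kernels, we have
\[
  p_n - q_n \,=\, \sum_{j=0}^{n-1}q_1^{*j}*(p_1-q_1)*p_1^{*(n-1-j)}
  \,\le\, \sum_{j=0}^{n-1}p_1^{*j}*(p_1-q_1)*p_1^{*(n-1-j)}~.
\]
Integrating over the diagonal and permuting the factors cyclically, we
obtain
\[
  Z_\nu(n) - Z_\nu^\Omega(n) \,\le\, n\iint(p_1-q_1)(x,y)\,p_{n-1}(y,x)
  \d x\d y~.
\]
We use \eqref{exit} when $x \in \Omega'$, and $p_1 - q_1 \le p_1$ when $x
\in M'$. Together with Lemma~\ref{deform}, this gives \eqref{Zsplit}. \QED

\subsection{The cost of a loop}

The remaining term in \eqref{Zsplit} is governed by a quantity which does
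not depend on $\nu$. For $x \in M$ and $n \ge 2$, let
\[
  S_n(x) \,=\, \min\Bigl\{\sum_{i=0}^{n-1}\dist(\phi_1(x_i),x_{i+1})^2
  \,;\, x_1,\dots,x_{n-1} \in M\,,~ x_0 = x_n = x\Bigr\}~.
\]

\begin{lemma}\label{loop}
There exists $B_d \ge 1$, depending only on $d$, such that the following
estimates hold for all sufficiently small $\nu$, all $n \ge 2$ and all $x
\in M'$:
\begin{align}\label{loopup}
  p_n^\nu(x,x) \,&\le\, e^{B_dn}\,\nu^{-d/2}\exp\Bigl(-\frac{\min(S_n(x),
  r_0^2)}{26\,\nu}\Bigr)~, \\ \label{looplow}
  Z_\nu(n) \,&\ge\, c\,e^{-B_dn}\,\nu^{-1/2}\exp\Bigl(-\frac{8S_n(x)}{\nu}
  \Bigr)~.
\end{align}
\end{lemma}

\proof At time $t = 1$, Lemma~\ref{gauss} implies
\begin{equation}\label{unit}
  (41\nu)^{-d/2}e^{-r^2/\nu} \,\le\, p_1(x,y) \,\le\, \nu^{-d/2}
  e^{-\min(r,r_0)^2/(13\nu)}~,
\end{equation}
where $r = \dist(\phi_1(x),y)$. We write
\[
  p_n(y_0,y_0) \,=\, \int_{M^{n-1}}\prod_{i=0}^{n-1}p_1(y_i,y_{i+1})
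  \d y_1\cdots\d y_{n-1}~, \quad \hbox{with } y_n = y_0~,
\]
and we set $\rho_i = \dist(\phi_1(y_i),y_{i+1})$.

If $y_0 = x$, then $\sum_i\min(\rho_i,r_0)^2 \ge \min(S_n(x),r_0^2)$. We
apply this to one half of the exponent in the upper bound \eqref{unit}.
With the other half, we estimate the factor $i = n-1$ by $\nu^{-d/2}$, and
we integrate successively over $y_{n-1},\dots,y_1$. Each integration
contributes at most $2(26\pi)^{d/2}$ if $\nu$ is small. This proves
\eqref{loopup}.

For the lower bound, let $(x_i)$ be a minimizing loop for $S_n(x)$, and
$d_i = \dist(\phi_1(x_i),x_{i+1})$. We slide this loop along the flow. Fix
$s_0 \in (0,1/2]$ so small that the arc $\Gamma = \{\phi_s(x)\,;\,0 \le s
\le s_0\}$ has diameter at least $c > 0$, uniformly for $x \in M'$. If $s
\in [0,s_0]$ and $y_i \in B(\phi_s(x_i),\sqrt\nu)$ for all $i$, then by
\eqref{lip}
\[
  \rho_i \,\le\, e\sqrt\nu + e^sd_i + \sqrt\nu \,\le\, 2d_i + 4\sqrt\nu~,
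  \quad \hbox{hence}\quad \rho_i^2 \,\le\, 8d_i^2 + 32\nu~.
\]
Restricting the integral to these balls and using the lower bound in
\eqref{unit}, we obtain
\[
  p_n(y_0,y_0) \,\ge\, \bigl(41^{-d/2}e^{-32}\kappa_d\bigr)^n\,\nu^{-d/2}
  \,e^{-8S_n(x)/\nu}~,
\]
whenever $\dist(y_0,\Gamma) < \sqrt\nu$. Estimate \eqref{looplow} now
follows from \eqref{Zdiag} and \eqref{tube}. \QED

\subsection{Comparison of two diffusivities}

Fix $R > 0$, and call $\nu$ {\em exceptional} if $\Sigma(\nu) > R$. We set
\begin{equation}\label{ndef}
  l(\nu) \,=\, \log(1/\nu)~, \qquad n(\nu) \,=\,
  \Bigl\lceil\frac{d}{R}\,l(\nu)\Bigr\rceil + 1~.
\end{equation}
If $\nu$ is exceptional and small enough, then $N_\nu(R) = 0$, and
\eqref{Zbound} gives
\begin{equation}\label{flat}
  |Z_\nu(n) - 1| \,\le\, C\nu^{d/2} \,\le\, \frac12~, \quad
  \hbox{for all } n \ge n(\nu)~.
\end{equation}
For $n = n(\nu)$, the first two terms in the right-hand side of
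\eqref{Zsplit} tend to zero as $\nu \to 0$. Thus, for any small
exceptional $\nu$, there exists a point $x \in M'$ such that
\begin{equation}\label{return}
  p_n^\nu(x,x) \,\ge\, \frac{c}{n}~, \quad \hbox{where}\quad n = n(\nu)~.
\end{equation}
We now show that the loop responsible for \eqref{return} creates a peak in
the trace for larger diffusivities.

\bigskip\noindent{\bf Proof of Theorem~\ref{thm2}:}
We take $R = C_d := \max(8dB_d,d^2)$ and $K_d = 2000\,d$. We claim that
there exists $\nu_0 \in (0,1)$ such that
\begin{equation}\label{claim}
  \nu, \nu' \hbox{ exceptional}\,,\quad (\nu')^2 \le \nu \le \nu' \le
  \nu_0 \quad\Longrightarrow\quad \nu' \le K_d\,\nu~.
\end{equation}
Indeed, let $l = l(\nu)$ and $n = n(\nu)$, so that $B_dn \le l/8 + 2B_d$.
Let $x$ be as in \eqref{return}. Comparing with \eqref{loopup}, we find
\[
  \min(S_n(x),r_0^2) \,\le\, 26\,\nu\Bigl(B_dn + \frac{d}{2}\,l +
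  \log\frac{n}{c}\Bigr) \,\le\, 26\,d\,\nu\,l~,
\]
if $\nu_0$ is small. The right-hand side is then less than $r_0^2$, hence
$S_n(x) \le 26\,d\,\nu\,l$.

Since $n \ge n(\nu')$, we have $Z_{\nu'}(n) \le 3/2$ by \eqref{flat}. On
the other hand $(\nu')^{-1/2} \ge e^{l/4}$. Applying \eqref{looplow} with
diffusivity $\nu'$, we obtain
\[
  \frac32 \,\ge\, c\,\exp\Bigl(\frac{l}{4} - \frac{l}{8} - 2B_d -
  208\,d\,l\,\frac{\nu}{\nu'}\Bigr)~.
\]
For large $l$ this forces $208\,d\,\nu/\nu' \ge 1/9$, which proves
\eqref{claim}.

Let $\nu_1$ be the supremum of the exceptional values in $(0,\nu_0]$, and
let $\nu_{j+1}$ be the supremum of those in $(0,\nu_j^2)$. We stop if
there are none. If $\nu \in [\nu_j^2,\nu_j]$ is exceptional, we apply
\eqref{claim} with exceptional values $\nu'$ tending to $\nu_j$, and we
find $\nu \ge \nu_j/K_d$. Therefore all exceptional values in $(0,\nu_0]$
lie in the intervals $[\nu_j/K_d,\nu_j]$. Undoing the normalization $L =
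1$, we obtain \eqref{main2}. \QED

\bigskip\noindent{\bf Proof of Proposition~\ref{prop3}:}
In view of Theorem~\ref{thm1}, we can assume that the flow has no closed
orbit and that its zeros are hyperbolic.

\noindent\textbf{i)} Fix $n$ so large that the first term in
\eqref{Zsplit} is less than $1/4$. The function $\dist(\phi_n(x),x)$ has a
positive minimum on $M'$. By Lemma~\ref{gauss}, the other two terms in
\eqref{Zsplit} tend to zero as $\nu \to 0$, so that $Z_\nu(n) \le 1/2$ for
small $\nu$. Using \eqref{Zbound} for all $R < \Sigma(\nu)$, we deduce
that $1/2 \le C\nu^{-d/2}e^{-(n-1)\Sigma(\nu)}$. Thus
\[
  \limsup_{\nu\to0}\frac{\Sigma(\nu)}{\log(1/\nu)} \,\le\,
  \frac{d}{2(n-1)}~,
\]
and $n$ is arbitrarily large.

\noindent\textbf{ii)} If \eqref{conj} fails, then for any $R > 2d$ there
are arbitrarily small exceptional values of $\nu$. Let $x$ and $n$ be as
in \eqref{return}, and let $r = \dist(\phi_n(x),x)$. The upper bound in
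\eqref{twosided} gives
\[
  \min(r,r_0)^2 \,\le\, 2\nu\,e^{2n}\Bigl(\frac{d}{2}\,l(\nu) +
  \log\frac{n}{c}\Bigr)~.
\]
Since $l(\nu) = Rn/d + \OO(1)$, it follows that $n^{-1}\log r \le 1 -
R/(2d) + o(1)$ as $\nu \to 0$. We conclude by a diagonal argument, letting
$R \to \infty$. \QED


\appendix
\section{Appendix}\label{appendix}

We prove here the two lemmas stated in the introduction. We use Lidskii's
theorem \cite{Si}: the trace of a trace class operator is the sum of its
nonzero eigenvalues, counted with algebraic multiplicity.

For $t > 0$, the operator $e^{-tP_\nu}$ is the square of a Hilbert-Schmidt
operator. It is therefore of trace class, and its trace is given by
\eqref{Zdiag}. The generalized eigenspace of $e^{-tP_\nu}$ for an
eigenvalue $z \neq 0$ is finite-dimensional and invariant under the
semigroup. Hence it is the sum of the generalized eigenspaces of $P_\nu$
for the eigenvalues $\lambda$ with $e^{-t\lambda} = z$. It follows that
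\begin{equation}\label{lidskii}
  Z_\nu(t) \,=\, 1 + \sum_{\lambda_j\neq0}e^{-t\lambda_j}~,
\end{equation}
where $\lambda_j$ are the eigenvalues of $P_\nu$. In the same way,
$Z_\nu^\Omega(t)$ is the sum of $e^{-t\lambda}$ over the Dirichlet
eigenvalues $\lambda$.

\medskip\noindent{\bf Proof of Lemma~\ref{trace}.}\\[1mm]
\textbf{i)} Applying the Gram-Schmidt procedure to the Jordan chains of
$A$, we obtain an orthonormal family $(e_j)$ in $D(A)$ on which $A$ is
triangular. Thus $\langle Ae_j,e_j\rangle = \lambda_j$, and $\Re\lambda_j
\ge h(e_j)$. Jensen's inequality for the spectral measure of $H$ gives
\[
  e^{-t\Re\lambda_j} \,\le\, e^{-t\,h(e_j)} \,\le\,
  \langle e^{-tH}e_j,e_j\rangle~,
\]
and it remains to sum over $j$.

\noindent\textbf{ii)} As $u$ is divergence-free, we have $\Re\langle P_\nu
f,f\rangle = \nu\|\nabla f\|^2$. By \textbf{i)} and Weyl's law,
\begin{equation}\label{weyl}
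  \sum_je^{-\Re\lambda_j} \,\le\, \Tr e^{\nu\Delta} \,\le\,
  C\nu^{-d/2}~, \quad \hbox{for } \nu \le 1~.
\end{equation}
In \eqref{lidskii}, each eigenvalue with $\Re\lambda_j \le R$ contributes
at most $1$ in modulus, and each of the others contributes at most
$e^{-R(t-1)}e^{-\Re\lambda_j}$. This proves \eqref{Zbound}. \QED

\medskip\noindent{\bf Proof of Lemma~\ref{elem}.}
By the first inequality in \eqref{weyl}, which holds for all $\nu > 0$,
the infimum in \eqref{Sigmadef} is attained at some eigenvalue $\lambda$.
Let $\psi \neq 0$ satisfy $P_\nu^*\psi = \bar\lambda\psi$. Then $\psi$ has
zero mean, and $\langle\theta(t),\psi\rangle =
e^{-\lambda t}\langle\theta_0,\psi\rangle$. The condition
$\langle\theta_0,\psi\rangle = 0$ defines a proper closed subspace of the
real functions with zero mean, because it fails for $\Re\psi$ or for
$\Im\psi$. Outside this subspace we have $\|\theta(t)\| \ge
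c\,e^{-\Sigma(\nu)t}$.

Conversely, the spectral radius of $e^{-P_\nu}$ on functions with zero
mean is $e^{-\Sigma(\nu)}$. Hence $t^{-1}\log\|\theta(t)\| \to
-\Sigma(\nu)$ as $t \to \infty$. The conclusion follows from the energy
identity, which can be written as $\frac{\rm d}{{\rm d}t}
\log\|\theta(t)\| = -\nu/\ell(t)^2$. \QED


\end{document}
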